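\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\at}{\mathrm{at}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}

\title[Singular continuous spectrum for internal waves]{Singular continuous spectrum for internal waves\\ in polygonal aquariums}
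\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the operator governing internal waves in a polygon can have singular continuous spectrum. This happens in explicit aquariums, such as a rectangle with two square obstacles, and the singular continuous spectrum then fills the whole frequency band. There is no absolutely continuous spectrum in these aquariums, no ray is focused, and yet the normal modes are incomplete. The proof identifies part of the resolvent with the period matrix of a genus two surface and establishes a spectral gap for a random walk on the space of complex frequencies.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded polygonal domain, possibly with holes. The stream function of two-dimensional internal waves driven at frequency $\lambda\in(0,1)$ is modeled by the Poincar\'e problem
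\begin{equation}\label{eq:waves}
(\partial_t^2\Delta+\partial_{x_2}^2)u=f(x)\cos\lambda t,\qquad u|_{t=0}=\partial_tu|_{t=0}=0,\qquad u|_{\partial\Omega}=0 .
\end{equation}
Give $H^1_0(\Omega)$ the inner product $\langle u,\varphi\rangle=\int_\Omega\nabla u\cdot\nabla\bar\varphi$, and define a self-adjoint operator $0\le P\le 1$ on it by
\begin{equation}\label{eq:P}
\langle Pu,\varphi\rangle=\int_\Omega\partial_{x_2}u\,\partial_{x_2}\bar\varphi\,dx .
\end{equation}
It is conjugate by the Dirichlet Laplacian $\Delta_\Omega$ to the operator $\partial_{x_2}^2\Delta_\Omega^{-1}$ of \cite{Ral73,DWZ,Li}. Equation \eqref{eq:waves} becomes $(\partial_t^2+P)u=\Delta_\Omega^{-1}f\cos\lambda t$, and its energy is $\mathsf E(t)=\|\partial_tu\|^2+\langle Pu,u\rangle$.

Determining the spectral type of $P$ is a problem that goes back to Sobolev \cite{Sob54}. Two kinds of behavior are well understood in polygons. In a rectangle with sides parallel to the axes, the normal modes form a basis, and resonant forcing gives $\mathsf E(t)\asymp t^2$. When a sloping wall focuses the rays onto a hyperbolic attractor, the spectrum is locally absolutely continuous and $\mathsf E(t)=O(t)$, see \cite{Li}. To our knowledge it has been open whether the remaining spectral type occurs in any polygon. We show that it does.

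\begin{theorem}\label{thm:main}
Let $\Omega$ be a staggered aquarium (see Definition~\ref{def:staggered}), for instance
\begin{equation}\label{eq:example}
\Omega=\big((0,6)\times(0,5)\big)\setminus\big([1,2]^2\cup[3,4]^2\big).
\end{equation}
Then the singular continuous spectrum of $P$ is $[0,1]$. In every open interval $\mathcal J\subset(0,1)$ there are uncountably many $\lambda$ such that, for some $f\in C_{\rm c}^\infty(\Omega;\R)$ depending only on $\mathcal J$, the solution to \eqref{eq:waves} satisfies
\[
\mathsf E(t)/t\to\infty,\qquad \mathsf E(t)/t^2\to0\qquad\text{as }t\to\infty .
\]
\end{theorem}

\subsection{Assumptions on the domain}
A \emph{chord} is a maximal open segment contained in $\Omega$.

\begin{definition}\label{def:right}
A bounded domain $\Omega$ is a \emph{right-angled aquarium with $g$ obstacles} if $\partial\Omega$ is a disjoint union of simple closed polygons $C_0,\dots,C_g$ with sides parallel to the axes and vertices in $\Q^2$. We let $C_0$ be the outer one.
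\end{definition}

\begin{definition}\label{def:staggered}
Let $\Omega$ be a right-angled aquarium with two obstacles. For $i,j\in\{1,2\}$, let $m_{ij}$ be the integral of $1/\mathrm{length}(I)$ over the chords $I$ that are parallel to the $x_i$-axis and join $C_j$ to $C_0$, taken with respect to the other coordinate. We call $\Omega$ \emph{staggered} if
\begin{enumerate}
\item no chord parallel to an axis joins $C_1$ to $C_2$, and
\item $m_{11}m_{22}\ne m_{12}m_{21}$.
\end{enumerate}
\end{definition}

In \eqref{eq:example} we have $m_{11}=\frac54$, $m_{12}=\frac56$ and $m_{21}=m_{22}=\frac43$, so this domain is staggered.

\subsection{Spectral result}
In the presence of obstacles, an impermeable wall only forces the stream function to be constant on each $C_j$. We therefore also consider
\[
\mathcal H:=\{u\in H^1(\Omega): u|_{C_0}=0,\ u|_{C_j}\text{ is constant for }1\le j\le g\},
\]
and the operator $P^\natural$ defined by \eqref{eq:P} on $\mathcal H$. This is the operator obtained by working with all divergence-free velocity fields tangent to $\partial\Omega$. We parameterize the spectrum by the slope of the rays:
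\begin{equation}\label{eq:z}
\lambda^2=z(\tau):=\frac{\tau^2}{1+\tau^2}.
\end{equation}

\begin{theorem}\label{thm:spectral}
Let $\Omega$ be a right-angled aquarium. The following holds for both $P$ and $P^\natural$.
\begin{enumerate}
\item There is no absolutely continuous spectrum.
\item The eigenvalues in $(0,1)$ are the numbers $z(\theta)$ with $\theta>0$ rational. They have infinite multiplicity.
\item If $\Omega$ is staggered, the singular continuous spectrum is $[0,1]$.
\end{enumerate}
\end{theorem}

\begin{Remarks}
1. Part (3) is the main point. Here is the mechanism. The response of the fluid to the boundary values on the two obstacles is a $2\times2$ matrix $Z(\tau)$, holomorphic for $\Im\tau>0$, and the boundary measure of $\Im Z$ is a spectral measure. We sample this measure by a random walk in $\tau$. To end at an eigenvalue, the walk must visit a set of traps. The natural measure of the states of arithmetic height at most $t$ grows like a power of $t$, while that of the traps among them is $O(\log^2t)$. A spectral gap shows that the walk can miss all the traps.

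\noindent
2. We use $g=2$ through the fact that $\tr(X\adj Y)$ is a symmetric bilinear form on $2\times2$ matrices. We make no claim about polygons with irrational side lengths, or about the singular continuous spectrum of aquariums that are not staggered.
\end{Remarks}

\subsection{Related works}
The early theory of $P$ is due to John \cite{Joh41}, Aleksandryan \cite{Ale60} and Ralston \cite{Ral73}. Pure point spectrum is known for ellipses and rectangles, see Colin de Verdi\`ere--Li \cite{CL}. See Backus--Rieutord \cite{BR} for the question of completeness of modes in rotating fluids. Attractors were observed by Maas et al.\ \cite{Maas97}. The associated absolutely continuous spectrum was studied by Colin de Verdi\`ere--Saint-Raymond \cite{CS20} on closed surfaces, by Dyatlov--Wang--Zworski \cite{DWZ} in smooth domains, and by Troitskaya \cite{Tro} and Li \cite{Li} in domains with corners. J\'ez\'equel--Wang \cite{JW} added viscosity. The closest earlier result is that of Fokin \cite{Fok93,Fok94}, who constructed smooth convex domains with singular continuous spectrum.

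Our starting point comes from \cite{Li}, which builds on \cite{DWZ}. At a non-real frequency the equation factors into two Cauchy--Riemann operators $L^\pm$, a solution is encoded by the one-form $(L^+u)\,d\ell^+$ even when there are corners, and its flux is a Dirichlet integral. In \cite{Li} this form is restricted to the boundary and the corners are treated by the Mellin transform. We continue it across the boundary instead, and right-angled corners become removable singularities.

We also borrow the following ideas. Cauchy--Riemann operators on flat surfaces, their boundary values in the direction parameter, and the Hodge norm are the tools of Forni \cite{For97,For02}. Our use of transvections in \S\ref{sec:monodromy} is modeled on Singh--Venkataramana \cite{SV14}, whose criterion was applied to square-tiled surfaces in \cite{BK}. Sampling harmonic functions by a walk on a cocompact set follows Lyons--Sullivan \cite{LS84}. The weight in \S\ref{sec:propagation} is a matrix analogue of Sullivan's invariant measure for the geodesic flow \cite{Sul79}.

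\subsection{Organization of the paper}
In \S\ref{sec:setup} we recall the ray dynamics on the double of $\Omega$. In \S\ref{sec:reduction} we express spectral measures through the period matrix and compute its monodromy. Parts (1) and (2) of Theorem~\ref{thm:spectral} are proved in \S\ref{sec:ac}. The estimates on the random walk, including the spectral gap of Proposition~\ref{prop:gap}, occupy \S\ref{sec:propagation}. They are combined in \S\ref{sec:sc} to give part (3). Theorem~\ref{thm:main} is deduced in \S\ref{sec:evolution}.

\section{Dynamical setup}\label{sec:setup}
Rescale $\Omega$ so that its vertices lie in $\Z^2$. Glue two copies $\Omega_\pm$ of $\overline\Omega$ along the boundary to get a closed surface $S$ of genus $g$, and put
\[
\xi=(x_1,\pm x_2)\quad\text{on }\Omega_\pm .
\]
These charts extend across the sides by reflection, with transition maps in $\{\xi\mapsto\pm\xi+2\Z^2\}$. Thus $S$ is an oriented flat surface, and the corners become cone points of angle $\pi$ or $3\pi$. It is a finite cover of $\R^2/(\pm1,2\Z^2)$, branched only over the images of $\Z^2$.

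For $\tau$ in the upper half plane $\HH$, the local coordinate $\xi_1+\tau\xi_2$ makes $S$ a compact Riemann surface $S_\tau$. For real $\theta$, the level sets of $\xi_1+\theta\xi_2$ form a foliation $\mathcal F_\theta$, whose leaves project to the rays at frequency $\sqrt{z(\theta)}$. We write $\mathcal F_\infty$ for the horizontal foliation.

Let $a_j\in H_1(S;\Z)$ be the loop that follows an arc from $C_0$ to $C_j$ in $\Omega_+$ and returns along the same arc in $\Omega_-$. Let $b_j$ be $C_j$, oriented as part of $\partial\Omega_+$. These classes form a symplectic basis for the intersection form $c\cdot c'$. Denote by $A$ and $B$ the Lagrangian subspaces of $H_1(S;\R)$ spanned by the $a_j$ and by the $b_j$.

We use the following standard facts about square-tiled surfaces, see \cite{Vee89,GJ00}. The affine automorphisms of $S$ with derivative in $\PSL_2(\Z)$ map onto a subgroup of finite index, with finite kernel. Choosing a torsion-free subgroup of finite index and lifting its free generators, we get:
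\begin{enumerate}
\item[(A1)] A free subgroup $\Gamma\subset\PSL_2(\Z)$ of finite index acts on $S$ by area-preserving affine maps, so that $\gamma:S_\tau\to S_{\gamma\tau}$ is biholomorphic. Let $\rho:\Gamma\to\Sp_{2g}(\Z)$ be the action on homology.
\item[(A2)] If $\theta\in\Q\cup\{\infty\}$, then $\mathcal F_\theta$ decomposes $S$ into cylinders of closed leaves. Some parabolic $\gamma_\theta\in\Gamma$ fixing $\theta$ acts as a product of Dehn twists in these cylinders. Thus $\rho(\gamma_\theta)=1+N_\theta$, where $N_\theta$ is a nonzero multiple of
\[
\sum_{\text{cylinders}}\frac{\text{height}}{\text{circumference}}\ c\otimes c .
\]
Here $c$ is the class of a closed leaf, and $c\otimes c$ acts by $c'\mapsto(c\cdot c')c$. In particular $N_\theta^2=0$, and $W_\theta:=\operatorname{Ran}N_\theta$ is a rational isotropic subspace.
\item[(A3)] If $\theta$ is irrational, the flow along $\mathcal F_\theta$ on the orientation double cover of the foliation is ergodic. This cover is connected, since $S$ has a cone point of angle $\pi$.
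\end{enumerate}
We choose the $\gamma_\theta$ compatibly with conjugation in $\Gamma$.

Let $d$ be the hyperbolic distance on $\HH$, and integrate over $\HH$ with respect to hyperbolic area. For $\theta\in\Q\cup\{\infty\}$, let $\mathcal B_\theta$ be the horoball at $\theta$ which is a $\PSL_2(\Z)$-translate of $\{\Im\tau>4\}$. Distinct horoballs are at distance more than $2$. Their complement $\HH_0$ is connected, and $\Gamma$ has a bounded fundamental domain $D$ in it. The \emph{collar} $\mathcal C_\theta$ is the set of points of $\HH_0$ within distance $1$ of $\mathcal B_\theta$.

\section{Reduction to the period matrix}\label{sec:reduction}

\subsection{Continuation across the boundary}
For $\tau\ne0$ with $\Im\tau\ge0$, put
\begin{gather*}
\ell^\pm=x_1\pm\tau x_2,\qquad L^\pm=\tfrac12(\partial_{x_1}\pm\tau^{-1}\partial_{x_2}),\\
q_\tau(u,\varphi)=\int_\Omega\big(\tau\,\partial_{x_1}u\,\partial_{x_1}\varphi-\tau^{-1}\partial_{x_2}u\,\partial_{x_2}\varphi\big)\,dx .
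\end{gather*}
Then $du=(L^+u)\,d\ell^++(L^-u)\,d\ell^-$, and for $\tau\ne i$,
\begin{equation}\label{eq:qP}
q_\tau(u,\bar\varphi)=-(\tau+\tau^{-1})\langle(P^\natural-z(\tau))u,\varphi\rangle,\qquad u,\varphi\in\mathcal H .
\end{equation}
The same holds with $P$ on $H^1_0(\Omega)$. For $f\in L^2(\Omega)$ we study the problem
\begin{equation}\label{eq:bvp}
u\in\mathcal H,\qquad q_\tau(u,\varphi)=-\int_\Omega f\varphi\,dx\quad\text{for all }\varphi\in H^1_0(\Omega).
\end{equation}
Write $\tilde f=\pm f$ on $\Omega_\pm$.

\begin{lemma}\label{lem:glue}
The formula $\alpha=\pm(L^\pm u)\,d\ell^\pm$ on $\Omega_\pm$ gives a bijection from the solutions of \eqref{eq:bvp} to the $L^2$ one-forms on $S$ which are pointwise multiples of $d\xi_1+\tau\,d\xi_2$ and satisfy
\begin{equation}\label{eq:dalpha}
\int_Sd\chi\wedge\alpha=-\frac12\int_S\chi\tilde f\,d\xi\quad\text{for all }\chi\in H^1(S).
\end{equation}
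Moreover,
\begin{equation}\label{eq:flux}
\frac i2\int_S\alpha\wedge\bar\alpha=\frac12\Im q_\tau(u,\bar u)=\frac{\Im\tau}2\int_\Omega\big(|\partial_{x_1}u|^2+|\tau|^{-2}|\partial_{x_2}u|^2\big)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Subscripts $\pm$ denote restrictions to $\Omega_\pm$. The two sheets have opposite orientations, so
\[
2\int_Sd\chi\wedge\alpha=\int_\Omega d(\chi_++\chi_-)\wedge(\alpha_+-\alpha_-)+\int_\Omega d(\chi_+-\chi_-)\wedge(\alpha_++\alpha_-).
\]
If $\alpha$ comes from $u\in\mathcal H$, then
\[
\alpha_+-\alpha_-=du,\qquad \alpha_++\alpha_-=\tau^{-1}\partial_{x_2}u\,dx_1+\tau\,\partial_{x_1}u\,dx_2 .
\]
The first integral on the right then vanishes, because $u$ is locally constant on $\partial\Omega$. The second is $q_\tau(u,\chi_+-\chi_-)$. Since $\chi_+-\chi_-$ ranges over $H^1_0(\Omega)$, conditions \eqref{eq:bvp} and \eqref{eq:dalpha} are equivalent.

Conversely, let $\alpha$ satisfy \eqref{eq:dalpha}. Taking $\chi_+=\chi_-$ shows that $\alpha_+-\alpha_-$, extended by zero, is closed on $\R^2$. It is therefore $du$ for a unique $u\in\mathcal H$. As $d\ell^+$ and $d\ell^-$ are independent, $\alpha$ comes from $u$. Formula \eqref{eq:flux} is a direct computation.
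\end{proof}

\subsection{Period matrix and spectral measures}
Let $\tau\in\HH$. By \eqref{eq:flux} and the Lax--Milgram lemma, \eqref{eq:bvp} has a unique solution with prescribed values $v=(u|_{C_j})_j\in\C^g$, and it depends holomorphically on $\tau$. Let $u_j$ be the solution with $f=0$ and $u_j|_{C_k}=\delta_{jk}$, and put
\[
Z_{jk}(\tau):=\tfrac12q_\tau(u_j,u_k),\qquad Y(\tau):=\Im Z(\tau).
\]
The form $\alpha_j$ attached to $u_j$ is closed and of type $(1,0)$ on $S_\tau$. It is holomorphic away from the cone points by Weyl's lemma, and across them because it is in $L^2$. The two formulas for $(\alpha_j)_+\pm(\alpha_j)_-$ and Stokes' theorem give
\[
\int_{a_k}\alpha_j=\delta_{jk},\qquad\int_{b_k}\alpha_j=Z_{jk}.
\]
Hence $Z(\tau)$ is the period matrix of $S_\tau$. By Herglotz's theorem, the positive definite harmonic matrices $\Im Z$ and $\Im(-Z^{-1})$ are Poisson integrals of nonnegative matrix measures on $\R\cup\{\infty\}$. We call these their \emph{boundary measures}.

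\begin{lemma}\label{lem:measures}
On $(0,\infty)$, the boundary measure of $\Im Z$ is a positive smooth multiple of the pullback, by $\theta\mapsto z(\theta)$, of the matrix spectral measure of $P$ for some vectors $\psi_1,\dots,\psi_g$. The same holds for $\Im(-Z^{-1})$ and $P^\natural$.
\end{lemma}

\begin{proof}
Let $h_j$ be the harmonic function with the same boundary values as $u_j$. Define $\psi_j\in H^1_0(\Omega)$ by $\langle\psi_j,\varphi\rangle=\int\partial_{x_2}h_j\,\partial_{x_2}\bar\varphi$. By \eqref{eq:qP} we have $u_j=h_j-(P-z)^{-1}\psi_j$, and so
\[
2Z_{jk}=q_\tau(u_j,h_k)=q_\tau(h_j,h_k)+(\tau+\tau^{-1})\langle(P-z)^{-1}\psi_j,\psi_k\rangle .
\]
Next, let $e_j\in\mathcal H$ represent the functional $\varphi\mapsto\varphi|_{C_j}$. Then \eqref{eq:qP} gives $(\tau+\tau^{-1})(P^\natural-z)u_j=-2\sum_kZ_{jk}e_k$, that is,
\[
2\langle(P^\natural-z)^{-1}e_j,e_k\rangle=(\tau+\tau^{-1})(-Z^{-1})_{jk}.
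\]
Near $(0,\infty)$ the functions $q_\tau(h_j,h_k)$, $\tau+\tau^{-1}$ and $z(\tau)$ are holomorphic. On $(0,\infty)$ they are real, with $\tau+\tau^{-1}>0$ and $z'>0$. The lemma follows by Stieltjes inversion.
\end{proof}

\subsection{Hodge norm}
For a real class $c=\sum_j(m_ja_j+n_jb_j)$, put $\pi(c)=m+Z(\tau)n$. The Hodge norm is
\[
\|c\|_\tau^2:=\overline{\pi(c)}^{\,T}\,Y(\tau)^{-1}\pi(c).
\]
This is the supremum of $|\int_c\alpha|^2$ over holomorphic forms with $\frac i2\int\alpha\wedge\bar\alpha=1$. It satisfies $|c\cdot c'|\le\|c\|_\tau\|c'\|_\tau$, and (A1) gives $\|\rho(\gamma)c\|_{\gamma\tau}=\|c\|_\tau$.

For a real Lagrangian subspace $\Lambda$, define $Y_\Lambda(\tau)\in\Sym^2\Lambda$ as the dual quadratic form:
\[
Y_\Lambda(\tau)(v,v):=\sup_{0\ne c\in\Lambda}\frac{v(c)^2}{\|c\|_\tau^2},\qquad v\in\Lambda^* .
\]
Complete a basis of $\Lambda$ to a real symplectic basis. Then $Y_\Lambda$ is the imaginary part of the period matrix in that basis, so \emph{it is harmonic in $\tau$}. In particular $Y_A=\Im Z$ and $Y_B=\Im(-Z^{-1})$. By invariance and by Harnack's inequality,
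\begin{equation}\label{eq:harnack}
Y_{\rho(\gamma)\Lambda}(\gamma\tau)=\rho(\gamma)_*Y_\Lambda(\tau),\qquad Y_\Lambda(\tau')\le e^{d(\tau,\tau')}Y_\Lambda(\tau).
\end{equation}

\subsection{Monodromy}\label{sec:monodromy}
We use two theorems of Deligne and Schmid on polarized variations of Hodge structure over a quasi-projective curve \cite[Theorems 7.22 and 7.25]{Sch73}. The rational monodromy representation is completely reducible, and the Hodge components of a global flat section are flat.

\begin{lemma}\label{lem:monodromy}
Let $\Omega$ be staggered. Then $\rho(\Gamma)$ is Zariski dense in $\Sp_4$, and it contains $1+\sum R_{jk}\,a_j\otimes a_k$ for all $R$ in a lattice $\mathcal R$ of symmetric $2\times2$ matrices.
\end{lemma}

\begin{proof}
1. Let $G\subset\rho(\Gamma)$ be a subgroup of finite index with connected Zariski closure. Put $T_c^t=1+t\,c\otimes c$, and let $\mathcal V$ be the set of rational classes $c$ such that $T_c^t\in G$ for some rational $t\ne0$. This set is invariant under $G$ and under rational scaling.

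The horizontal and vertical closed leaves are doubles of chords. Such a leaf has class $\pm a_j$ if the chord joins $C_j$ to $C_0$, and class $0$ if both ends lie on one boundary component. By (A2) and Definition~\ref{def:staggered}(1), $N_\infty$ and $N_0$ are nonzero multiples of $m_{i1}\,a_1\otimes a_1+m_{i2}\,a_2\otimes a_2$ with $i=1$ and $i=2$ respectively. Definition~\ref{def:staggered}(2) now gives $a_1,a_2\in\mathcal V$.

\noindent
2. We claim that $G$ acts irreducibly on $H_1(S;\Q)$. Decompose this space into irreducible summands. Since $T^t_{a_j}-1$ has rank one, it is nonzero on exactly one summand $H^{(j)}$. This summand contains $a_j$ and a vector not orthogonal to $a_j$, so it is symplectic.

Suppose that $\dim H^{(1)}=2$. As $T^t_{a_2}$ preserves $H^{(1)}$ and its symplectic complement, $a_2$ lies in one of them. It is orthogonal to $a_1$ and independent of it, so it lies in the complement, which is then $H^{(2)}$. An endomorphism commuting with $G$ preserves the lines through $a_1$ and $a_2$, so it is scalar on each $H^{(j)}$. Thus the commutant of $G$ is $\C\oplus\C$.

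Let $J$ be the complex structure on $H_1(S;\R)$ defined by $S_\tau$. The second quoted theorem, applied to endomorphisms, shows that conjugation by $e^{sJ}$ preserves the commutant. By continuity in $s$ it fixes both projections. So $J$ preserves each $H^{(j)}$, and $a_1$ is orthogonal to $a_2$ for the Hodge norm. This means $Y_{12}=0$. But Hopf's lemma gives
\[
2Y_{12}(i)=\int_\Omega\nabla h_1\cdot\nabla h_2\,dx=\int_{C_2}\partial_\nu h_1<0,
\]
which proves the claim.

\noindent
3. By Step 2, neither of the polynomials $M\mapsto Ma_1\cdot a_j$, $j=1,2$, vanishes identically on $G$. The Zariski closure of $G$ is connected, so their product does not vanish identically either. We get $c\in\mathcal V$ with $c\cdot a_1\ne0$ and $c\cdot a_2\ne0$. Applying powers of $T^t_{a_1}$ and $T^t_{a_2}$ shows that $\mathcal V\supset c+\mathcal L$ for a lattice $\mathcal L$ of rational vectors in $A$.

Choose $0\ne a_0\in\mathcal L$ with $a_0\cdot c=0$. For sufficiently divisible $t$,
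\[
T^{2t}_{a_0}=T^t_{c+a_0}\,T^t_{c-a_0}\,T_c^{-2t}\in G .
\]
The vectors $a_0,a_1,a_2$ are pairwise independent, so their squares span $\Sym^2A$. This gives $\mathcal R$.

\noindent
4. The Lie algebra of the Zariski closure of $G$ contains $c\otimes c$ for all $c\in\mathcal V$. A quadratic form vanishing on $\mathcal V$ vanishes on the hyperplane $\R c+A=a_0^\perp$ and on its $G$-translates. By Step 2 there are at least four of these, so the form is zero. Hence the elements $c\otimes c$ span $\mathfrak{sp}_4$.
\end{proof}

\section{Eigenvalues and absolutely continuous spectrum}\label{sec:ac}
In this section $g$ is arbitrary.

\begin{lemma}\label{lem:nonconstant}
Let $\Lambda$ be a real Lagrangian and $v\in\Lambda^*\otimes\C$. Then $Y_\Lambda(\tau)(v,\bar v)$ is not a positive constant.
\end{lemma}

\begin{proof}
For $y\ge1$ we have $Z(iy)=iY(iy)$. For real boundary values $v$, the number $2Y(iy)(v,v)$ is the minimum of $\int(y|\partial_{x_1}u|^2+y^{-1}|\partial_{x_2}u|^2)$ over $u\in\mathcal H$ with those values. Extending $u$ by constants and using the Poincar\'e inequality in $x_1$, we find $Y(iy)\asymp y$. Therefore $\|c\|_{iy}^2\asymp y^{-1}|m|^2+y|n|^2$.

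Let $v\in\Lambda^*$ be real. If $v$ does not vanish on $\Lambda\cap A$, then $Y_\Lambda(iy)(v,v)\to\infty$. If it does, then $|v(c)|\le C|n|$ on $\Lambda$, and $Y_\Lambda(iy)(v,v)\to0$. Apply this to the real and imaginary parts of a complex $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}(1)]
1. Since $P^\natural-(P\oplus0)$ has finite rank, the Kato--Rosenblum theorem reduces us to $P$. Fix a real $f\in L^2(\Omega)$. Let $E_\tau(v,f)$ denote the quantity \eqref{eq:flux} for the solution of \eqref{eq:bvp} with boundary values $v$. Write this solution as $u=h+\varphi$, where $h\in\mathcal H$ is independent of $\tau$ and $\varphi\in H^1_0(\Omega)$. Then
\[
2E_\tau(v,f)=\Im\Big(q_\tau(u,\bar h)+\int_\Omega f\varphi\,dx\Big).
\]
So $E_\tau(v,f)$ is nonnegative and harmonic in $\tau$. Its square root is a seminorm in $(v,f)$. With $f_0=\Delta_\Omega^{-1}f$, we have
\[
E_\tau(v,0)=Y(\tau)(v,\bar v),\qquad 2E_\tau(0,f)=\Im\frac{\langle(P-z)^{-1}f_0,f_0\rangle}{\tau+\tau^{-1}} .
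\]
The vectors $f_0$ span a dense subspace. By Fatou's theorem it suffices to show that $E_\tau(0,f)$ cannot have a nontangential limit $L\in(0,\infty)$ at an irrational $\theta$. Assume that it does.

\noindent
2. Choose $\epsilon_j\to0$ with $\tau_j=\theta+i\epsilon_j\in\HH_0$, and $\gamma_j\in\Gamma$ with $\gamma_j^{-1}\tau_j\in D$. The Dirichlet integral of a real function on $S_{\tau_j}$ is
\[
\mathcal D_j(U)=\int_S\big(\epsilon_j^{-1}|\partial_{\xi_2}U-\theta\,\partial_{\xi_1}U|^2+\epsilon_j|\partial_{\xi_1}U|^2\big)\,d\xi .
\]
By (A1) and the boundedness of $D$, we have $\int U^2\,d\xi\le C\mathcal D_j(U)$ for $U$ of mean zero, uniformly in $j$.

Let $U_j$ have mean zero and solve $\mathcal D_j(U_j,\chi)=\int\chi\tilde f\,d\xi$ for all $\chi$. Then $\mathcal D_j(U_j)$ and $\|U_j\|_{L^2}$ are bounded. Any weak limit of the $U_j$ is constant along $\mathcal F_\theta$, so it vanishes by (A3). It follows that $\mathcal D_j(U_j)=\int U_j\tilde f\,d\xi\to0$.

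The $(1,0)$-form $\alpha=i\partial U_j$ on $S_{\tau_j}$ satisfies \eqref{eq:dalpha}. Lemma~\ref{lem:glue} therefore provides $v_j\in\C^g$ with $E_{\tau_j}(v_j,f)=\frac14\mathcal D_j(U_j)\to0$.

\noindent
3. By Harnack's inequality, $E_{\gamma_j\tau}(v_j,f)\to0$ locally uniformly in $\tau$. Also $E_{\gamma_j\tau}(0,f)\to L$ locally uniformly, because $\gamma_j\tau\to\theta$ nontangentially. The triangle inequality gives $Y(\gamma_j\tau)(v_j,\bar v_j)\to L$. If $g=0$ this is absurd.

Otherwise, \eqref{eq:harnack} shows that the left side is $Y_{\Lambda_j}(\tau)(v_j',\bar v_j')$, with $\Lambda_j=\rho(\gamma_j)^{-1}A$. The covectors $v_j'$ are bounded, so a subsequence of $(\Lambda_j,v_j')$ converges. The limit contradicts Lemma~\ref{lem:nonconstant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}(2)]
An eigenfunction of $P$ or $P^\natural$ with eigenvalue $z(\theta)$ solves \eqref{eq:bvp} with $\tau=\theta$ and $f=0$. Its form $\alpha=\phi\,(d\xi_1+\theta\,d\xi_2)$ is closed. Hence $\phi$ is an odd $L^2$ function on the orientation cover which is invariant under the flow. For irrational $\theta$ it vanishes by (A3).

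For rational $\theta$, let $U$ be a smooth function supported inside a cylinder of $\mathcal F_\theta$ and constant on its leaves. In Lemma~\ref{lem:glue} the form $dU$ corresponds to $u=U_+-U_-\in H^1_0(\Omega)$. For $\varphi\in\mathcal H$ we have $q_\theta(u,\varphi)=\int_\Omega d\varphi\wedge d(U_++U_-)=0$. This gives an infinite-dimensional space of eigenfunctions of both operators.
\end{proof}

\section{Propagation estimates}\label{sec:propagation}
From now on $\Omega$ is staggered. Fix $\Lambda_0\in\{A,B\}$, and let $\mathcal O=\rho(\Gamma)\Lambda_0$. For $\Lambda\in\mathcal O$ we write matrices in a basis $c_1,c_2$ of $\Lambda\cap H_1(S;\Z)$. Let $|\Lambda|$ be the Euclidean norm of $c_1\wedge c_2$, and put
\[
V(\tau,\Lambda):=\|c_1\wedge c_2\|_\tau,\qquad w(\tau,\Lambda):=\det Y_\Lambda(\tau)=V(\tau,\Lambda)^{-2}.
\]
These functions are $\Gamma$-invariant, and $V\asymp|\Lambda|$ for $\tau$ in a bounded set.

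\subsection{A Poincar\'e inequality on the orbit}
\begin{lemma}\label{lem:orbit}
There are a finite set $\mathcal S\subset\rho(\Gamma)$ and constants $C,\delta>0$ with the following properties. For every $\varphi:\mathcal O\to\R$ for which the left side is finite,
\begin{equation}\label{eq:poincare}
\sum_{\Lambda\in\mathcal O}\frac{\varphi(\Lambda)^2}{|\Lambda|^2}\le C\sum_{M\in\mathcal S}\sum_{\Lambda\in\mathcal O}\frac{(\varphi(M\Lambda)-\varphi(\Lambda))^2}{|\Lambda|^2}.
\end{equation}
Moreover, $\sum_{\Lambda\in\mathcal O,\,|\Lambda|\le t}|\Lambda|^{-2}\ge t^\delta$ for large $t$.
\end{lemma}

\begin{proof}
1. The Lagrangians transverse to $A$ are the graphs $\{m=Xn\}$ of symmetric matrices $X$. Their Pl\"ucker vectors are proportional to $\mathbf p(X)=(1,X,\det X)$. The lattice $\mathcal R$ of Lemma~\ref{lem:monodromy} acts by translating $X$, and translation by $R$ multiplies $|\Lambda|$ by a factor comparable to $|\mathbf p(X+R)|/|\mathbf p(X)|$.

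For large $t$, at least $ct^2$ points $R\in\mathcal R$ with $t\le|R|<2t$ lie within bounded distance of the cone $\det R=0$. For these, and for $X$ in a compact set $K$, we have $|\mathbf p(X+R)|\le C_Kt$. Summing over dyadic $t$, we see that
\begin{equation}\label{eq:diverge}
\sum_{R\in\mathcal R}|\mathbf p(X+R)|^{-2}=\infty\quad\text{uniformly for }X\in K .
\end{equation}

\noindent
2. By Zariski density, every real Lagrangian is transverse to some $\rho(\Gamma)$-translate of $A$. So the Lagrangian Grassmannian is covered by finitely many sets $K_i=M_iK$, $1\le i\le I$, with $M_i\in\rho(\Gamma)$ and $K$ a compact set of graphs. There is $k$ such that no point lies in more than $k$ of the translates of $K_i$ by $M_i\mathcal RM_i^{-1}$. By \eqref{eq:diverge} we can choose finite sets $\mathcal S_i\subset M_i\mathcal RM_i^{-1}$ with
\[
\sum_{M\in\mathcal S_i}|M\Lambda|^{-2}\ge4kI\,|\Lambda|^{-2}\quad\text{for }\Lambda\in K_i\cap\mathcal O .
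\]
Let $\mathcal S=\bigcup\mathcal S_i$. Multiplying by $\varphi(\Lambda)^2$ and summing gives
\begin{equation}\label{eq:expand}
4kI\sum_\Lambda\frac{\varphi(\Lambda)^2}{|\Lambda|^2}\le\sum_{i}\sum_{M\in\mathcal S_i}\sum_{\Lambda\in K_i}\frac{\varphi(\Lambda)^2}{|M\Lambda|^2}.
\end{equation}
On the right, use $\varphi(\Lambda)^2\le2\varphi(M\Lambda)^2+2(\varphi(M\Lambda)-\varphi(\Lambda))^2$. The first term contributes at most $2kI\sum\varphi(\Lambda)^2|\Lambda|^{-2}$, which can be absorbed. Since $|M\Lambda|\asymp|\Lambda|$ for $M\in\mathcal S$, we obtain \eqref{eq:poincare}.

Finally, apply \eqref{eq:expand} to the indicator function of $\{|\Lambda|\le t\}$. It shows that $\sum_{|\Lambda|\le t}|\Lambda|^{-2}$ is at least quadrupled when $t$ is multiplied by a fixed constant.
\end{proof}

\subsection{The random walk}
Consider the walk on $\HH$ which jumps to a uniformly distributed point of the hyperbolic disc of radius $1$ about its position. Observe it only at its visits to $\HH_0$, and let $Q(\tau,\tau')$ be the resulting transition density. The kernel $Q$ is symmetric and $\Gamma$-invariant, and it is bounded below on $\{d(\tau,\tau')<1\}$. The mean value property and optional stopping give
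\begin{equation}\label{eq:super}
Qh\le h\quad\text{on }\HH_0\quad\text{for every positive harmonic function $h$ on }\HH .
\end{equation}
For such $h$, let $\mathbb P^h_\tau$ be the law of the chain $\tau_0=\tau,\tau_1,\dots$ with transition density $Q(\tau,\tau')h(\tau')/h(\tau)$. The chain is killed with the missing probability. The Lagrangian $\Lambda$ stays fixed as it runs.

The chain can cross a horoball in one step. We first show that $V$ is unlikely to increase much when it does.

\begin{lemma}\label{lem:jump}
There is $C$ such that for all $\tau\in\HH_0$, $\Lambda\in\mathcal O$, $0\ne v\in\Lambda^*$ and $t\ge1$, the function $h=Y_\Lambda(v,v)$ satisfies
\[
\mathbb P^h_\tau\big(V(\tau_1,\Lambda)>t\,V(\tau,\Lambda)\big)\le C/t .
\]
\end{lemma}

\begin{proof}
1. We may assume that $t$ is large. By \eqref{eq:harnack}, only excursions into a horoball matter, and these start and end in its collar. There are finitely many horoballs modulo $\Gamma$. Fix one, and use a coordinate in which it is $\{\Im\tau>4\}$.

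By (A2) and periodicity, there is a matrix $N$ with $N^2=0$ such that $\|c\|_{s+iy}\asymp|e^{-sN}c|$ for $1\le y\le5$. Since $\dim\Lambda=2$, we have $h=\|a\|^2/V^2$ for some $a\in\Lambda$. Hence for $\tau'=\Re\tau+s+iy$ with $1\le y\le5$,
\[
\frac{V(\tau',\Lambda)}{V(\tau,\Lambda)}\asymp|p(s)|,\qquad\frac{h(\tau')}{h(\tau)}\asymp\frac{|e-sNe|^2}{|p(s)|^2}.
\]
Here $e$ is a unit vector, and $p$ is a vector-valued polynomial of degree at most $2$ with $|p(0)|=1$. Define
\[
G(s):=\frac{|e-sNe|^2}{(1+s^2)|p(s)|^2}.
\]
Apply \eqref{eq:super} to the Poisson kernel with pole at $\Re\tau+s$. It shows that $Q(\tau,\cdot)$ gives mass at most $C/(1+s^2)$ to the part of the collar over $\Re\tau+[s,s+1]$. The probability in question is therefore at most $C\int_{|p|\ge ct}G\,ds$. On the other hand, the Poisson formula in $\{\Im\tau>1\}$ gives $\int_\R G\,ds\le C$.

\noindent
2. If $p$ is constant there is nothing to prove. Otherwise choose $R>0$ so that
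\[
p(R\sigma)=p_0+p_1\sigma+p_2\sigma^2,\qquad\max(|p_1|,|p_2|)=1 .
\]
We have $|p|\le3$ on $[-R,R]$, and $|Ne|^2(1+s^2)\le2|e-sNe|^2+C$. Integrating $G$ over $[-R,R]$ and using $\int G\le C$, we get $R|Ne|^2\le C$. Thus
\begin{equation}\label{eq:G}
G(s)\le C\Big(\frac1{1+s^2}+\frac1R\Big)|p(s)|^{-2}.
\end{equation}

Next we claim that $\{\sigma:|p(R\sigma)|\le T\}$ has measure at most $CT$ for $T\ge1$. This is clear if $|p_2|=1$. If $|p_1|=1$, the component along $p_1$ shows that $|\sigma|\,|1+\beta\sigma|\le2T$ on this set, for some fixed real $\beta$. Either $|1+\beta\sigma|\ge\frac12$, and then $|\sigma|\le4T$. Or $|\beta\sigma|\ge\frac12$, and then $|\sigma+\beta^{-1}|\le4T$. This proves the claim.

Summing over dyadic $T$ gives $\int_{|p|\ge ct}|p|^{-2}\,ds\le CR/t$. Together with \eqref{eq:G}, this proves the lemma.
\end{proof}

\subsection{Spectral gap}
A \emph{section} is a measurable assignment of a nonnegative matrix $X(\tau,\Lambda)\in\Sym^2\Lambda$ to each $(\tau,\Lambda)\in\HH_0\times\mathcal O$, which transforms under $\Gamma$ as in \eqref{eq:harnack}. For example, $Y=Y_\Lambda(\tau)$ is a section. The operator $Q$ acts on sections in the variable $\tau$, and $QY\le Y$ by \eqref{eq:super}.

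Let $\mathcal X=D\times\mathcal O$, with the product of area and counting measure, and put
\[
\|X\|^2:=\int_{\mathcal X}\tr\big((XY^{-1})^2\big)\,w .
\]

\begin{proposition}\label{prop:gap}
There is $\kappa<1$ such that $\|QX\|\le\kappa\|X\|$ for every section $X$.
\end{proposition}

\begin{proof}
1. Assume that $\|X\|<\infty$. For symmetric $2\times2$ matrices put $[X_1,X_2]=\tr(X_1\adj X_2)$. This form is bilinear, symmetric and independent of the integral basis, and it is nonnegative on nonnegative matrices. Note that $[X_1,Y]=w\tr(X_1Y^{-1})$. Define
\[
F=XY^{-1},\quad U=XY^{-1}X,\quad \widetilde X=QX,\quad\widetilde F=\widetilde XY^{-1},\quad\widetilde U=\widetilde XY^{-1}\widetilde X .
\]
Then $\|X\|^2=\int_{\mathcal X}[U,Y]$ and $\|QX\|^2=\int_{\mathcal X}[\widetilde U,Y]$.

The function $Q(\tau,\tau')[U(\tau',\Lambda),Y(\tau,\Lambda)]$ is $\Gamma$-invariant and $Q$ is symmetric. Writing $\HH_0$ as the union of the translates of $D$, we may therefore exchange $\tau$ and $\tau'$:
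\begin{equation}\label{eq:transport}
\int_{\mathcal X}[QU,Y]=\int_{\mathcal X}[U,QY]\le\|X\|^2 .
\end{equation}

\noindent
2. Fix $(\tau,\Lambda)$, and put $K(\tau')=F(\tau')-\widetilde F(\tau)$. Expanding, and using $FY=X$ and $QY\le Y$, we find
\[
\int_{\HH_0}Q(\tau,\tau')\,K(\tau')Y(\tau')K(\tau')^T\,d\tau'=QU-2\widetilde U+\widetilde F(QY)\widetilde F^T\le QU-\widetilde U .
\]
If $d(\tau,\tau')<1$, then \eqref{eq:harnack} gives
\[
[KY(\tau')K^T,Y(\tau)]\ge e^{-1}w\tr(KYK^TY^{-1})\ge(2e)^{-1}w\,(\tr K)^2 .
\]
Put $\eta=\tr F$ and $\tilde\eta=\tr\widetilde F$. Combining these bounds with \eqref{eq:transport} yields
\begin{equation}\label{eq:variance}
\|X\|^2-\|QX\|^2\ge c\,\mathcal E,\qquad\mathcal E:=\int_{\mathcal X}w\int_{\substack{\tau'\in\HH_0\\ d(\tau,\tau')<1}}|\eta(\tau',\Lambda)-\tilde\eta(\tau,\Lambda)|^2\,d\tau' .
\end{equation}

\noindent
3. We claim that for every bounded $D'\subset\HH_0$,
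\begin{equation}\label{eq:chain}
\sum_{\Lambda\in\mathcal O}|\Lambda|^{-2}\int_{D'}\int_{D'}|\eta(\tau,\Lambda)-\eta(\tau',\Lambda)|^2\,d\tau\,d\tau'\le C_{D'}\,\mathcal E .
\end{equation}
Cover a connected compact subset of $\HH_0$ containing $D'$ by finitely many relatively open sets of diameter less than $\frac12$. Suppose that $\tau$ and $\tau'$ range over two of these sets which meet. Then the bound follows by comparing both values of $\eta$ with $\tilde\eta$ at a third point of the first set, averaging over that point, and using $\Gamma$-invariance. The general case follows by chaining.

Let $\varphi(\Lambda)$ be the mean of $\eta(\cdot,\Lambda)$ over $D$. By invariance, $\varphi(\rho(\gamma)\Lambda)$ is the mean of $\eta(\cdot,\Lambda)$ over $\gamma^{-1}D$. So \eqref{eq:chain} bounds the right side of \eqref{eq:poincare} by $C\mathcal E$, and it also bounds $\int_{\mathcal X}(\eta-\varphi)^2w$ by $C\mathcal E$. The eigenvalues of $F$ are nonnegative, so $\tr F^2\le\eta^2\le2\tr F^2$. Lemma~\ref{lem:orbit} now gives
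\[
\|X\|^2\le\int_{\mathcal X}\eta^2w\le C\mathcal E ,
\]
and the proposition follows from \eqref{eq:variance}.
\end{proof}

\section{Singular continuous spectrum}\label{sec:sc}

\subsection{Traps}
Let $Y_\Lambda^\at$ be the Poisson integral of the restriction to $\Q\cup\{\infty\}$ of the boundary measure of $Y_\Lambda$. It transforms as in \eqref{eq:harnack}. Define the set of \emph{traps} by
\[
\mathcal T_\Lambda:=\bigcup_{\theta:\ W_\theta\cap\Lambda\ne0}\mathcal C_\theta,\qquad\mathcal T:=\{(\tau,\Lambda):\tau\in\mathcal T_\Lambda\}.
\]

\begin{lemma}\label{lem:trap}
Let $\tau\in\HH_0$, $0\ne v\in\Lambda^*$ and $h=Y_\Lambda(v,v)$. Then
\[
Y^\at_\Lambda(\tau)(v,v)\le h(\tau)\,\mathbb P^h_\tau(\tau_n\in\mathcal T_\Lambda\text{ for some }n\ge0).
\]
\end{lemma}

\begin{proof}
1. Suppose that the boundary measure has an atom at $\theta\in\Q\cup\{\infty\}$. Use a coordinate in which $\theta=\infty$, and let $y=\Im\tau$. Then $Y_\Lambda\ge y\,c\otimes c$ for some $0\ne c\in\Lambda$, so $\|c\|^2_\tau\le1/y$.

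Let $0\ne c'\in\ker N_\theta$, and choose a Lagrangian $\Lambda'\ni c'$. The function
\[
\|c'\|_\tau^{-2}=\inf\{Y_{\Lambda'}(\tau)(v',v'):v'(c')=1\}
\]
is positive, superharmonic and periodic. The minimum principle on a punctured disc shows that it is bounded below as $y\to\infty$. Hence $|c\cdot c'|\le\|c\|_\tau\|c'\|_\tau\to0$. So $c\in(\ker N_\theta)^\perp=W_\theta$, and $\mathcal C_\theta\subset\mathcal T_\Lambda$.

\noindent
2. In the same coordinate, the Poisson kernel $\Pi_\theta$ is a multiple of $y$. Reweight the steps of the original walk on $\HH$ by $y'/y$. The increments of $\log y$ are then independent, identically distributed and bounded. Their mean is positive by Jensen's inequality. So this walk eventually stays in $\mathcal B_\theta$, and its last point in $\HH_0$ lies in $\mathcal C_\theta$. Decomposing according to the first visit to $\mathcal T_\Lambda$, we get
\[
\Pi_\theta=\sum_{n\ge0}(\mathbf 1_{\HH_0\setminus\mathcal T_\Lambda}Q)^n(\mathbf 1_{\mathcal T_\Lambda}\Pi_\theta)\quad\text{on }\HH_0 .
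\]
Sum over the atoms, and use $Y^\at_\Lambda(v,v)\le h$ on the right side. The result is the stated bound.
\end{proof}

Let $\mu$ be the measure on $\mathcal X$ with density $w$, and put $\mathcal X_r=\mathcal X\cap\{V\le e^r\}$.

\begin{lemma}\label{lem:count}
There are $C,\delta>0$ such that for large $r$,
\[
e^{\delta r}\le\mu(\mathcal X_r)<\infty,\qquad\mu(\mathcal T\cap\mathcal X_r)\le Cr^2 .
\]
\end{lemma}

\begin{proof}
There are finitely many rational Lagrangians of bounded height, and the lower bound comes from Lemma~\ref{lem:orbit}.

The set $D$ meets finitely many collars. Each corresponding $W_\theta$ lies in a rational Lagrangian, which an element of $\Sp_4(\Z)$ maps to $A$. So it suffices to count the rational Lagrangians that meet $A$ nontrivially. The Pl\"ucker coordinates of $c_1\wedge c_2$, ordered as in $\mathbf p(X)$, are integers with $p_0p_4=p_1p_3-p_2^2$. The condition $\Lambda\cap A\ne0$ reads $p_0=0$, and then $(p_1,p_2,p_3)=l(j^2,jk,k^2)$ with $j,k,l\in\Z$. There are $O(t\log t)$ such triples of size at most $t$, and $O(t)$ choices of $p_4$. A dyadic sum gives $\sum|\Lambda|^{-2}\le C\log^2t$ over these $\Lambda$ with $|\Lambda|\le t$.
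\end{proof}

\begin{proposition}\label{prop:incomplete}
We have $Y_{\Lambda_0}^\at\ne Y_{\Lambda_0}$.
\end{proposition}

\begin{proof}
1. Let $r$ be large, and put
\[
r_n=(r+n)^2,\qquad X_n=\mathbf 1_{\mathcal T\cap\{V\le e^{r_n}\}}\,Y .
\]
These are sections, and $\|X_n\|\le Cr_n$ by Lemma~\ref{lem:count}. Proposition~\ref{prop:gap} gives
\begin{equation}\label{eq:sum}
\sum_{n\ge0}\|Q^nX_n\|\le C\sum_{n\ge0}\kappa^n(r+n)^2\le Cr^2 .
\end{equation}

\noindent
2. Let $(\tau,\Lambda)\in\mathcal X_r$ and $h=Y_\Lambda(v,v)$. Since $r_{n+1}-r_n\ge r+n$, Lemma~\ref{lem:jump} shows that
\[
\mathbb P_\tau^h\big(V(\tau_n,\Lambda)>e^{r_n}\text{ for some }n\big)\le C\sum_{n\ge0}e^{-r-n}\le Ce^{-r}.
\]
The probability that $\tau_n\in\mathcal T_\Lambda$ and $V(\tau_n,\Lambda)\le e^{r_n}$ is $(Q^nX_n)(v,v)/h(\tau)$. Apply Lemma~\ref{lem:trap} to the two vectors of a $Y_\Lambda(\tau)$-orthonormal basis of $\Lambda^*$, and add the results. We obtain
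\[
\tr(Y^\at Y^{-1})\le Ce^{-r}+\sum_{n\ge0}\tr\big((Q^nX_n)Y^{-1}\big)\quad\text{on }\mathcal X_r .
\]

\noindent
3. Take norms in $L^2(\mathcal X_r,\mu)$. By \eqref{eq:sum} and Lemma~\ref{lem:count},
\[
\Big(\frac1{\mu(\mathcal X_r)}\int_{\mathcal X_r}\big(\tr(Y^\at Y^{-1})\big)^2\,d\mu\Big)^{1/2}\le Ce^{-r}+Cr^2e^{-\delta r/2}.
\]
The right side tends to $0$ as $r\to\infty$. If $Y^\at_{\Lambda_0}=Y_{\Lambda_0}$, then $Y^\at_\Lambda=Y_\Lambda$ for all $\Lambda\in\mathcal O$ by \eqref{eq:harnack}, and the left side equals $2$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectral}(3)}
Let $\nu$ be the restriction to $\R\setminus\Q$ of the boundary measure of $Y_{\Lambda_0}$. It is nonzero by Proposition~\ref{prop:incomplete}.

The group $\Gamma$ is free, while $\rho(\Gamma)$ contains $\Z^3$. So $\ker\rho$ is a nontrivial normal subgroup of the lattice $\Gamma$. Its limit set is therefore the whole circle $\R\cup\{\infty\}$, on which it acts minimally. By \eqref{eq:harnack}, the function $Y_{\Lambda_0}-Y_{\Lambda_0}^\at$ is invariant under $\ker\rho$, and hence so is the support of $\nu$. Thus $\nu$ has full support.

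Apply Lemma~\ref{lem:measures}, with $\Lambda_0=A$ for $P$ and $\Lambda_0=B$ for $P^\natural$. It shows that every open interval in $(0,1)$ carries spectral mass outside $\{z(\theta):\theta\in\Q\}$. By parts (1) and (2) of the theorem, this mass is singular continuous. \qed

\section{Evolution problem}\label{sec:evolution}

\subsection{Proof of Theorem~\ref{thm:main}}
The spectral statement is Theorem~\ref{thm:spectral}(3). Fix $\mathcal J$. Since $\Delta_\Omega^{-1}C_{\rm c}^\infty(\Omega)$ is dense in $H^1_0(\Omega)$, there is a real $f\in C^\infty_{\rm c}(\Omega)$ such that the spectral measure $\nu_f$ of $\sqrt P$ for $\Delta_\Omega^{-1}f$ has a nonzero singular continuous part in $\mathcal J$. Solving for $\partial_tu+i\sqrt P\,u$ gives
\[
\mathsf E(t)=\int\Big|\int_0^te^{-is\sigma}\cos\lambda s\,ds\Big|^2d\nu_f(\sigma).
\]
By dominated convergence, $\mathsf E(t)/t^2\to\frac14\nu_f(\{\lambda\})$. If $|\sigma-\lambda|\le1/t$ and $t$ is large, the inner integral has modulus at least $t/4$. Hence
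\[
\mathsf E(t)/t\ge\tfrac1{16}\,t\,\nu_f\big([\lambda-1/t,\lambda+1/t]\big).
\]
By the differentiation theorem for measures, the right side tends to infinity for almost every $\lambda$ with respect to the singular continuous part of $\nu_f$. Almost every such $\lambda$ is also not an atom of $\nu_f$. These $\lambda$ form an uncountable subset of $\mathcal J$. \qed

\end{document}
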